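\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem~\ref{thm-main}}
\newtheorem*{thmB}{Theorem~\ref{thm-bad}}
\newtheorem*{corC}{Corollary~\ref{cor-threshold}}
\theoremstyle{definition}
\newtheorem{notat}[thm]{Notation}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Kbm}[1]{\overline{\mathcal{M}}_{0,0}(#1)}
\newcommand{\bG}{\mathbf{G}}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[Singularities in all degrees]{The singularities of spaces of rational curves of all degrees on general hypersurfaces}
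\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\PP^n$ be a very general complex hypersurface of degree $d$. If $n+1-d\geq 60\sqrt n$, we prove that the Kontsevich stack $\Kbm{X,e}$ has terminal singularities for every $e$. If $2\leq n-d\leq\sqrt{n/2}$, we prove that it is not even log canonical for large $e$. So the singularities become canonical in all degrees at $n=d+\Theta(\sqrt d)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\PP^n$ be a complex hypersurface of degree $d$, and let $\Kbm{X,e}$ be the stack of genus $0$ stable maps to $X$ of degree $e\geq1$. For smooth $X$ of degree $d\leq2$ this stack is smooth, so we assume $d\geq3$ throughout. Extending work of Harris, Roth and Starr \cite{HRS}, Riedl and Yang \cite{RY} proved that if $d\leq n-2$ and $X$ is general, then $\Kbm{X,e}$ is an irreducible local complete intersection (lci) of the expected dimension $(n+1-d)e+n-4$.

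Less is known about its singularities. Let $\PP^N$ be the space of degree $d$ hypersurfaces, and let $C_d\to\PP^N$ be the family with fibers $\Kbm{X,e}$. Starr \cite[Thm.~7.5, Cor.~7.6]{S} proved that $C_d$ and its general fiber are canonical when $d+e\leq n$. On a given hypersurface this covers finitely many degrees. Glas \cite{G} and Glas and Hase-Liu \cite{GH} reached all degrees by the circle method. They show that the open substack of maps with smooth domain is terminal for every smooth $X$, provided $n$ exceeds a bound of order $2^dd^3$. This leaves the following form of \cite[Question~1.1]{S}.

\begin{ques}
What is the least integer $n(d)$ such that, for all $n\geq n(d)$ and very general $X\subset\PP^n$ of degree $d$, every $\Kbm{X,e}$ is canonical?
\end{ques}

Our main theorem has no restriction on $e$.

\begin{thmA}
Suppose $n+1-d\geq60\sqrt n$. For every $e\geq1$ there is a dense open set $\Omega\subset\PP^N$ over which $C_d$ is flat, such that $C_d|_\Omega$ and all its fibers $\Kbm{X,e}$ are integral, normal lci stacks of the expected dimension with terminal singularities.
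\end{thmA}

One has to pass to an open set. Indeed, the locus in $C_d$ where the curve lies in a hyperplane contained in $X$ has dimension $ne+O(1)$, which exceeds the expected dimension of $C_d$ for large $e$. The order $\sqrt n$ is also necessary.

\begin{thmB}
Suppose $m=n-d\geq2$ and $2m(m-1)\leq n-3$, and let $X$ be general. Then $\Kbm{X,e}$ is not canonical for $e>m(2m-1)$, and it is not log canonical for $e>m(2m-1)+1$.
\end{thmB}

\begin{corC}
For $d\geq5$ we have $d+\sqrt{d/2}<n(d)\leq d+60\sqrt d+3600$.
\end{corC}

We do not determine the best constant in front of $\sqrt d$; see Section~\ref{sec-conj}.

\subsection{The variational approach}
We start from an idea of Clemens, Ein and Voisin \cite{C,E,V}. A curve on a general hypersurface follows every first order deformation of the equation, and one gains information by twisting these deformations. We apply this to the rank conditions that govern the local equations of the moduli space. Multiplying the resulting identities by binary forms of degree $\nu$ lets us perturb the equation by polynomials whose coefficients vary along the curve. For $\nu$ of order $e/\sqrt n$, a very degenerate curve would have to absorb more perturbations than it has parameters.

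\subsection{Detailed summary}
Sections~\ref{sec-disc} and~\ref{sec-lin} are preparatory. The first shows that $h$ equations without linear terms define a terminal singularity if all nontrivial combinations of their quadratic terms have rank at least $2h+2$. The second collects facts about subspaces of binary forms. In Section~\ref{sec-def} we prove Proposition~\ref{prop-h}, which implies that $h^1(f^*T_X(-1))\leq\frac92e\sqrt n$ for every map $f:\PP^1\to X$ of degree $e$. In Section~\ref{sec-rank} we use it to verify the rank condition for maps through a fixed point. The main theorem follows in Section~\ref{sec-proof}, by building a stable map one component at a time. Section~\ref{sec-covers} finds bad singularities along the multiple covers of certain lines.

\section{Discrepancies of a complete intersection}\label{sec-disc}

Schemes are of finite type over $\CC$. Terminal, canonical and log canonical schemes are normal by definition. These properties are local in the smooth topology, so they make sense for stacks. We use two known results.
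\begin{enumerate}
\item[(T)] If an effective Cartier divisor $D\subset Y$ is a terminal lci, then $Y$ is a terminal lci near $D$ \cite[Ch.~VI, \S5]{N}.
\item[(I)] If $Y$ is a normal lci of codimension $h$ in a smooth variety $M$, then $Y$ and $(M,h\cdot Y)$ have the same minimal log discrepancy along each proper closed subset of $Y$ \cite[Cor.~3.2]{EM}.
\end{enumerate}

\begin{lem}\label{lem-flat}
Let $Y\to B$ be flat. If $B$ and all closed fibers are terminal lci schemes, then so is $Y$.
\end{lem}

\begin{proof}
By flatness $Y$ is a normal lci. For smooth $B$, apply (T) repeatedly. In general, choose a resolution $B'\to B$ with divisorial exceptional locus. Then $Y'=Y\times_BB'$ is terminal and $Y'\to Y$ is proper and birational. The divisor $K_{Y'/Y}$ is the pullback of $K_{B'/B}$. So it is effective and its support contains the exceptional locus. Hence $Y$ is terminal.
\end{proof}

Rank conditions of the following kind appear in Pukhlikov's work on multi-quadratic singularities \cite[\S4]{Pu}.

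\begin{lem}\label{lem-quad}
Let $M$ be smooth, let $\sigma:M\to\CC^r$ be a morphism, and let $y\in Y=\sigma^{-1}(0)$. Put $h=\dim\operatorname{coker}d\sigma_y$. Suppose that for every nonzero linear form $\alpha$ with $\alpha\circ d\sigma_y=0$, the Hessian of $\alpha\circ\sigma$ has rank at least $2h+2$ on $\ker d\sigma_y$. Then near $y$ the scheme $Y$ is a terminal lci of codimension $r$.
\end{lem}

\begin{proof}
We use induction on $\dim M$. The case $h=0$ is clear, so let $h\geq1$. After cutting $M$ by $r-h$ equations with independent differentials, we may assume $r=h$ and $d\sigma_y=0$. Then $l=\dim M\geq2h+2$. Let $q_1,\dots,q_h$ be the quadratic terms of the equations, and let $Y'\subset\PP^{l-1}$ be their zero scheme.

Suppose the Jacobian of the $q_i$ has corank $h'$ at a point of $Y'$. A nontrivial combination of the $q_i$ which is singular there has Hessian of rank at least $2h+2$ on the tangent space of $\PP^{l-1}$. The tangent space of $Y'$ has codimension $h-h'$, so on it the rank is at least $2h'+2$. By induction, $Y'$ is a terminal complete intersection of codimension $h$.

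The affine cone over $Y'$ is normal by Serre's criterion. Blowing up its vertex gives a line bundle over $Y'$, with discrepancy $l-1-2h>0$. So the cone is terminal. As the $q_i$ form a regular sequence, $Y$ has codimension $h$ at $y$ and this cone is its tangent cone. Now apply (T) to the deformation to the normal cone of $y$ in $Y$.
\end{proof}

\begin{lem}\label{lem-nec}
Let $Y$ be a normal lci variety and $Z\subset Y$ an irreducible locally closed subset. Suppose $h\geq1$ and $\dim T_yY=\dim Y+h$ for all $y\in Z$. If $Y$ is log canonical, then $\codim_YZ\geq h$. If $Y$ is canonical, then $\codim_YZ>h$.
\end{lem}

\begin{proof}
Shrink $Y$ so that $Z$ is smooth and closed and $Y$ has codimension $h$ in a smooth variety $M$. The equations of $Y$ have zero differential along $Z$, so they lie in $I_Z^2$. The blowing up of $Z$ therefore has log discrepancy at most $(\codim_YZ+h)-2h$ for $(M,h\cdot Y)$. Apply (I).
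\end{proof}

\section{Linear algebra of binary forms}\label{sec-lin}

\begin{notat}
Let $P=\CC[s,t]$ and let $P_j$ be its part of degree $j$, with $P_j=0$ for $j<0$. A product of subspaces means the span of the products. The other vector spaces in this section are finite-dimensional.
\end{notat}

The first lemma is a case of Kronecker's normal form for pencils of matrices.

\begin{lem}\label{lem-kron}
Let $R\subset H\otimes P_l$ be a subspace. For $j\leq l$ put $R_j=\{r\in H\otimes P_j: rP_{l-j}\subset R\}$. There are nonzero elements $r_a\in R_{b_a}$ such that $R_j=\bigoplus_ar_aP_{j-b_a}$ for all $j\leq l$.
\end{lem}

\begin{proof}
Suppose a free $P$-module $E$, generated in degrees less than $j$, maps isomorphically onto $R_i$ in each degree $i<j$. Suppose $sy+tz\in E_j$ maps to zero. Then $y$ and $z$ map to $tr$ and $-sr$ for some $r$, and necessarily $r\in R_{j-2}$. Lifting $r$ to $E$ shows that $sy+tz=0$. So $E_j\to R_j$ is injective. Adjoin a basis of a complement of its image and continue.
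\end{proof}

\begin{lem}\label{lem-tensor}
In Lemma~\ref{lem-kron} let $l=2\nu$, and let $\tau$ be the codimension of $R_\nu$ in $H\otimes P_\nu$. Let $B$ be a space of binary forms of one degree. Then for $\nu\leq j\leq2\nu$,
\[
\dim\frac{H\otimes BP_j}{BR_j}\leq\frac{2\tau}{\nu+1}\dim BP_j .
\]
\end{lem}

\begin{proof}
Consider only the $r_a$ with $b_a\leq\nu$. Let $I$ index a maximal subset that is independent over $\CC(s,t)$ and contains all those with $b_a=0$. Let $I'$ index the rest. Put $\sigma=\sum_Ib_a$ and $p=\dim H-|I|\geq0$.

Some coordinate projection $H\to\CC^{|I|}$ is injective on the $\CC(s,t)$-span of these elements. Hence $\sum_{I\cup I'}(2\nu+1-b_a)\leq|I|(2\nu+1)$. Since $b_a\geq1$ on $I'$, we get
\[
2\sum_{I'}(\nu+1-b_a)\leq\sum_{I'}(2\nu+1-b_a)\leq\sigma .
\]
Therefore $\tau=p(\nu+1)+\sigma-\sum_{I'}(\nu+1-b_a)\geq p(\nu+1)+\sigma/2$.

The function $\beta(i)=\dim BP_i$ is concave for $i\geq-1$, because $BP_{i+1}=sBP_i+tBP_i$ and both summands contain $stBP_{i-1}$. As $\beta(-1)=0$, this gives $\beta(j-b_a)\geq\beta(j)(1-b_a/(j+1))$. Now $BR_j$ contains $\bigoplus_Ir_aBP_{j-b_a}$. So its codimension is at most $\beta(j)(p+\sigma/(j+1))\leq2\tau\beta(j)/(\nu+1)$.
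\end{proof}

\begin{lem}\label{lem-spread}
Let $K\subset V\otimes U$ be a subspace whose image in $V\otimes(U/U')$ has dimension at least $c\dim(U/U')$ for every subspace $U'\subset U$. Then for every subspace $T\subset\Hom(U,E)$, the contraction $V^\vee\otimes T\to\Hom(K,E)$ has rank at least $c\dim T$.
\end{lem}

\begin{proof}
If $\dim E=1$, the contraction is the transpose of $K\to V\otimes(U/T^\perp)$. In general a complete flag in $E$ filters $T$. This makes the contraction block triangular, with diagonal blocks of the kind just treated.
\end{proof}

The next argument is that of Flanders \cite{F}.

\begin{lem}\label{lem-proj}
Let $K\subset V\otimes E$ be a subspace and let $\pi:V\to\CC^k$ be a general linear map. There is a subspace $B\subset E$ such that
\[
\CC^k\otimes B\subset\pi(K),\qquad\dim\bigl(K\cap(V\otimes B)\bigr)\geq\dim K-k\dim E .
\]
\end{lem}

\begin{proof}
Let $K'$ be the kernel of $\pi:K\to\CC^k\otimes E$, and let $B$ be the smallest subspace with $K'\subset V\otimes B$. The rank of $\pi|_K$ is maximal, so $\pi'(K')\subset\pi(K)$ for every linear map $\pi':V\to\CC^k$. The spaces $\pi'(K')$ span $\CC^k\otimes B$.
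\end{proof}

The \emph{rank} of $\xi\in P_{2e-2}^\vee$ is the rank of the bilinear form $\xi(uv)$ on $P_{e-1}$.

\begin{lem}\label{lem-hankel}
Let $\Xi\subset P_{2e-2}^\vee$ be a subspace whose elements have maximal rank $\rho<2e/3$. Then there is a nonzero $g\in P_\rho$ such that every $\xi\in\Xi$ vanishes on $gP_{2e-2-\rho}$.
\end{lem}

\begin{proof}
We may assume $\rho>0$. By Sylvester's theorem, the apolar ideal of an element $\xi$ of rank $\rho$ is generated by a form $g_\xi$ of degree $\rho$ and a form of degree $2e-\rho$. Fix such a $\xi\in\Xi$. Its bilinear form has kernel $g_\xi P_{e-1-\rho}\neq0$. By maximality of the rank, the form of every $\xi'\in\Xi$ restricts to zero on this kernel. So $g_\xi^2$ is apolar to $\xi'$. If $\xi'$ has rank $\rho$, then $2\rho<2e-\rho$ forces $g_{\xi'}$ to divide $g_\xi^2$. There are finitely many divisors up to scalars, so one of them works for all of $\Xi$.
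\end{proof}

\section{Deforming a curve with the hypersurface}\label{sec-def}

\begin{notat}
Fix $e\geq1$. Put $c=n+1-d$, $V=\CC^{n+1}$ and $S_j=\operatorname{Sym}^jV^\vee$. Let $F\in S_d$ define a smooth hypersurface $X$. A map $f:\PP^1\to X$ of degree $e$ is given by a nowhere vanishing $x\in V\otimes P_e$ with $F(x)=0$. We regard the derivatives $dF_x,d^2F_x,\dots$ as $P$-multilinear forms on $V\otimes P$. Put $A_j=\{G(x):G\in S_j\}$ and $J=dF_x(V)\subset A_{d-1}$.

Let $W_j$ be the kernel, and $h_j$ the dimension of the cokernel, of
\[
dF_x:V\otimes P_{e-1+j}\longrightarrow P_{de-1+j}.
\]
Put $h=h_0$; by the Euler sequence, $h=h^1(f^*T_X\otimes\OO_{\PP^1}(-1))$. For a subspace $U\subset P_i$ put
\[
W(U)=(V\otimes U)\cap\ker dF_x,\qquad\phi(U)=\dim W(U)-c\dim U=d\dim U-\dim JU .
\]
Thus $\phi(P_{e-1})=h$, and $\phi(gU)=\phi(U)$ for each nonzero form $g$.
\end{notat}

Since $X$ is smooth, $J$ has no base point. So the $W_j$ are the spaces of sections of the twists of a bundle of rank $n$. For $i\geq0$, the elements of $W_j$ divisible by $s^i$ therefore form a subspace $s^iW_{j-i}$ of codimension at most $ni$. Also $\dim W_j-h_j=ce+nj$ for $j\geq-e$. Hence for $0\leq j\leq e$,
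\begin{equation}\label{eq-W}
\dim W_j\leq ce+h+nj,\qquad h_{-j}\leq h+nj .
\end{equation}
Two general elements $x_0,x_1\in A_1$ are coprime. So the sum $\sum_ix_0^ix_1^{j-i}P_{e-1}$ is direct, and it equals $P_{(j+1)e-1}$. It follows that
\begin{equation}\label{eq-pencil}
\dim A_{d-1}U\geq d\dim U\quad(U\subset P_{e-1}),\qquad A_jP_i=P_{je+i}\quad(i\geq e-1).
\end{equation}

\begin{lem}\label{lem-sard}
Let $Z\to S_d$ be a morphism and let $\Phi$ be a matrix of regular functions on $Z$. There is a dense open subset of $S_d$ such that, for each $z\in Z$ over it, the differential $T_zZ\to S_d$ has a linear section $G\mapsto\dot z_G$ with the following property: the derivative of $\Phi$ along each $\dot z_G$ maps $\ker\Phi_z$ into $\operatorname{im}\Phi_z$.
\end{lem}

\begin{proof}
Stratify $Z$ by smooth varieties on which $\Phi$ has constant rank. Apply generic smoothness to each stratum, and choose the section tangent to the stratum through $z$.
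\end{proof}

\begin{hyp}\label{hyp}
In this section and the next, $c\geq60\sqrt n$. As $n>c$, this implies $\sqrt n>60$ and $c>3600$. Also $F$ lies in the open sets given by Lemma~\ref{lem-sard} for the following finitely many pairs $(Z,\Phi)$.
\begin{enumerate}
\item For $p\leq e$ and $0\leq b_1,\dots,b_p\leq e-1$, the scheme of tuples $(F,x,u_1,\dots,u_p)$ with $F(x)=0$ and $u_i\in P_{b_i}$, with the map
\[
\Phi:\bigoplus_iV\otimes P_{e-1-b_i}\to P_{de-1},\qquad(w_i)\mapsto\sum_iu_i\,dF_x(w_i).
\]
\item The scheme of triples $(F,x,\alpha)$ with $F(x)=0$, $\alpha\in P_{de-1}^\vee$ and $\alpha\circ dF_x=0$, with the following symmetric form on $(V\otimes P_{e-1})\oplus P_{de-1}^\vee$:
\[
\Phi\bigl((v,\beta),(w,\gamma)\bigr)=\alpha(s\,d^2F_x(v,w))+\beta(dF_x(w))+\gamma(dF_x(v)).
\]
\end{enumerate}
\end{hyp}

We write $\dot x_G$, $\dot u_{i,G}$ and $\dot\alpha_G$ for the components of $\dot z_G$. Every expression that is linear in $G$ is extended $P$-linearly to $\bG=\sum G_a\otimes g_a\in S_d\otimes P_\nu$. For instance $\dot x_\bG=\sum g_a\dot x_{G_a}$ and $d\bG_x=\sum g_a\,d(G_a)_x$. On linear functionals $P$ acts by $(g\alpha)(y)=\alpha(gy)$. Differentiating $F(x)=0$ gives $\bG(x)+dF_x(\dot x_\bG)=0$. Hence
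\begin{equation}\label{eq-xdot}
\bG(x)=0\quad\Longrightarrow\quad\dot x_\bG\in W_{\nu+1}.
\end{equation}

\begin{prop}\label{prop-h}
Every subspace $B\subset P_{e-1}$ satisfies $\phi(B)\leq\frac92e\sqrt n$. In particular $h\leq\frac92e\sqrt n$.
\end{prop}

\begin{proof}
Put $\nu=\lfloor e/\sqrt n\rfloor$, so that $2\nu\leq e-1$. Choose $U_0$ maximizing $\phi$ among the subspaces of $P_{e-1-2\nu}$. Passing from $B$ to its elements divisible by $s^{2\nu}$ lowers $\dim W(B)$ by at most $2n\nu$. So
\begin{equation}\label{eq-loss}
\phi(B)\leq\phi(U_0)+2n\nu .
\end{equation}

Put $U=U_0P_{2\nu}\subset P_{e-1}$. We first show that $\phi(U)\geq\phi(U_0)$, by the device Petridis used for sumsets \cite{Pe}. For any two subspaces $B',B''$ of one degree,
\[
\phi(B'+B'')\geq\phi(B')+\phi(B'')-\phi(B'\cap B''),
\]
since $W$ commutes with intersections and $W(B')+W(B'')\subset W(B'+B'')$. If $B''=gU_0$, then $\phi(B'\cap B'')\leq\phi(B'')$ by maximality. So adding the spaces $gU_0$ one at a time, for the monomials $g$ of degree $2\nu$, never lowers $\phi$.

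Next define
\[
R=\{r\in S_{d-1}\otimes P_{2\nu}:r(x)U_0\subset JU\}.
\]
Let $\tau$ be as in Lemma~\ref{lem-tensor}, and put $\delta=2\tau/(\nu+1)$. Evaluation at $x$ maps $(S_{d-1}\otimes U)/U_0R$ onto $A_{d-1}U/JU$. By \eqref{eq-pencil} and Lemma~\ref{lem-tensor},
\begin{equation}\label{eq-delta}
\phi(U_0)\leq\phi(U)\leq\dim(A_{d-1}U/JU)\leq\delta e .
\end{equation}
It now suffices to prove $\delta\leq\frac52\sqrt n$. We do this by estimating in two ways the rank of
\begin{gather*}
\Theta:V^\vee\otimes S_{d-1}\otimes P_\nu\longrightarrow\Hom\bigl(W(U_0)\otimes P_\nu,\ P_{de-1}/JU\bigr),\\
\Theta(\ell\otimes r)(w\otimes g)=\ell(w)\,r(x)\,g .
\end{gather*}

The kernel of the multiplication map $S_{d-1}\otimes P_\nu\to\Hom(U_0\otimes P_\nu,P_{de-1}/JU)$ is $R_\nu$. So its image $T$ has dimension $\tau$. By maximality of $U_0$, the subspace $W(U_0)\subset V\otimes U_0$ satisfies the hypothesis of Lemma~\ref{lem-spread}. Thus $\Theta$ has rank at least $c\tau$.

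For the upper bound, write $U=\bigoplus_{i=1}^pu_iP_{e-1-b_i}$ by Lemma~\ref{lem-kron}. The $u_i$ with $b_i\leq e-1-2\nu$ generate an ideal containing $U_0$, hence $U$. So there are no other $u_i$, and $p\leq e/(2\nu+1)$. Each $w\in W(U_0)P_\nu$ can be written as $\sum u_iw_i$ with $w_i\in V\otimes P_{e-1-\nu-b_i}$. For $g\in P_\nu$, the tuple $(gw_i)$ lies in the kernel of the map $\Phi$ in Item (1) of Hypothesis~\ref{hyp}. The image of that map is $JU$. So for every $G\in S_d$,
\[
g\Bigl(dG_x(w)+d^2F_x(\dot x_G,w)+\sum_i\dot u_{i,G}\,dF_x(w_i)\Bigr)\in JU .
\]
Summing such relations, we see that $d\bG_x(W(U_0)P_\nu)\subset JU$ whenever $\bG\in S_d\otimes P_\nu$ has $\dot x_\bG=0$ and all $\dot u_{i,\bG}=0$. Here $\dot u_{i,\bG}$ lies in $P_{b_i+\nu}$, which has dimension at most $e$. By \eqref{eq-xdot}, these are at most $\dim W_{\nu+1}+pe$ linear conditions on the space $\{\bG:\bG(x)=0\}$.

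Let $D$ be the kernel of the surjection
\[
V^\vee\otimes S_{d-1}\otimes P_\nu\to S_{d-1}\otimes A_1P_\nu,\qquad\ell\otimes r\mapsto\ell(x)r .
\]
If $\theta=\sum\ell_a\otimes r_a\in D$, then $\bG=\sum\ell_ar_a$ satisfies $\bG(x)=0$. By the product rule, $\Theta(\theta)(w\otimes g)=d\bG_x(gw)$. So $\Theta|_D$ has rank at most $\dim W_{\nu+1}+pe$. Moreover $\Theta$ vanishes on $V^\vee\otimes R_\nu$. By Lemma~\ref{lem-tensor} applied to $A_1$, the subspace $D+V^\vee\otimes R_\nu$ has codimension at most $\delta(e+\nu+1)$. Using \eqref{eq-W}, we obtain
\[
\tfrac12c\delta(\nu+1)=c\tau\leq\delta(e+\nu+1)+ce+h+n(\nu+1)+\frac{e^2}{2\nu+1}.
\]
By \eqref{eq-loss} and \eqref{eq-delta}, $h\leq\delta e+2n\nu$. Dividing by $\nu+1>e/\sqrt n$ gives
\[
\tfrac12c\delta\leq\delta(2\sqrt n+1)+c\sqrt n+4n .
\]
Since $2\sqrt n+1\leq c/20$ and $4n\leq c\sqrt n/15$, we conclude that $\delta\leq\frac{64}{27}\sqrt n<\frac52\sqrt n$.
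\end{proof}

\section{The rank of the quadratic obstructions}\label{sec-rank}

\begin{prop}\label{prop-rank}
Let $\alpha\in P_{de-1}^\vee$ be nonzero with $\alpha\circ dF_x=0$. Then the form $Q(v,w)=\alpha(s\,d^2F_x(v,w))$ on $W_0$ has rank at least $2h+2$.
\end{prop}

\begin{proof}
We first claim that for some $G_0\in S_{d-2}$, the functional $\xi(y)=\alpha(sG_0(x)y)$ on $P_{2e-2}$ has rank at least $2e/3$. If not, Lemma~\ref{lem-hankel} and \eqref{eq-pencil} give a nonzero form $g$ of degree $\rho\leq e-1$ such that $\alpha$ vanishes on
\[
sgA_{d-2}P_{2e-2-\rho}=sgP_{de-2-\rho}.
\]
The divisor $\Delta$ of $sg$ has degree at most $e$, so $P_{e-1}$ surjects onto $H^0(\OO_\Delta(e-1))$. As $J$ has no base point, $JP_{e-1}$ surjects onto $H^0(\OO_\Delta(de-1))$. But $\alpha$ also vanishes on $JP_{e-1}$, so $\alpha=0$. This proves the claim. Fix such $G_0$ and $\xi$.

Suppose now that $Q$ has rank at most $2h+1$. Put
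\[
\nu=\lfloor4e/\sqrt n\rfloor\leq e-1,\qquad k=\lceil c/9\rceil+1 .
\]
For $j\in\{0,\nu\}$ define
\[
K_j=\{v\in W_{-j}:\alpha(s\,d^2F_x(v,w))=0\text{ for all }w\in W_j\}.
\]
The kernel of $Q$ has dimension at least $ce-h-1$. So the $v\in W_{-j}$ with $s^jv\in\ker Q$ form a space of dimension at least $ce-h-1-nj$. They are orthogonal to $s^jW_0$, which has codimension at most $nj$ in $W_j$. Hence $\dim K_j\geq ce-h-1-2nj$.

Choose a general $\pi=(\pi_1,\dots,\pi_k):V\to\CC^k$. Lemma~\ref{lem-proj} gives subspaces $B_j\subset P_{e-1-j}$ with
\[
\CC^k\otimes B_j\subset\pi(K_j),\qquad\dim W(B_j)\geq\dim K_j-ke .
\]
Proposition~\ref{prop-h} bounds both $h$ and $\phi(B_j)=\phi(s^jB_j)$. Therefore
\begin{align*}
c(2e-\dim B_0-\dim B_\nu)&\leq2\bigl(\tfrac92e\sqrt n+h+1+ke\bigr)+2n\nu\\
&\leq(26\sqrt n+2k+2)e\leq\bigl(\tfrac{59}{90}c+6\bigr)e<\tfrac23ce .
\end{align*}
So $\dim B_0+\dim B_\nu>4e/3$. If two subspaces of $P_{e-1}$ are orthogonal for $\xi$, their dimensions add up to at most $2e-\operatorname{rank}\xi\leq4e/3$. Thus
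\begin{equation}\label{eq-nonzero}
\xi(gB_\nu B_0)\neq0\quad\text{for every nonzero }g\in P_\nu .
\end{equation}

Next we use Item (2) of Hypothesis~\ref{hyp}. For $\bG\in S_d\otimes P_\nu$ put $L_\bG=d\bG_x+d^2F_x(\dot x_\bG,\cdot)$. Differentiating $\alpha\circ dF_x=0$ gives
\begin{equation}\label{eq-adot}
\dot\alpha_\bG\circ dF_x+\alpha\circ L_\bG=0\quad\text{on }V\otimes P_{e-1-\nu}.
\end{equation}
Let $v\in K_\nu$ and $w\in K_0$. By definition of $K_\nu$, there is $\beta\in P_{de-1+\nu}^\vee$ such that $\alpha(s\,d^2F_x(v,\cdot))+\beta\circ dF_x=0$ on $V\otimes P_{e-1+\nu}$. Then $(gv,g\beta)\in\ker\Phi$ for all $g\in P_\nu$. Likewise $(w,\gamma)\in\ker\Phi$ for some $\gamma$. As $\Phi$ is symmetric, its derivative along $\dot z_G$ vanishes on each pair of vectors in $\ker\Phi$. Summing these relations gives
\begin{multline}\label{eq-hess}
\alpha(s\,d^2\bG_x(v,w))+\dot\alpha_\bG(s\,d^2F_x(v,w))+\alpha(s\,d^3F_x(\dot x_\bG,v,w))\\
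+\beta(L_\bG w)+\gamma(L_\bG v)=0 .
\end{multline}

Let $E$ be the space of symmetric $k\times k$ matrices $q$ with entries in $P_\nu$ such that $q\cdot\pi(x)=0$. Then
\[
\dim E\geq\binom{k+1}2(\nu+1)-k(e+\nu+1)=\binom k2(\nu+1)-ke .
\]
To $q\in E$ associate $\bG=\frac12G_0\sum q_{ij}\pi_i\pi_j$. It satisfies
\[
\bG(x)=0,\qquad d\bG_x=0,\qquad d^2\bG_x(v,w)=G_0(x)\sum q_{ij}\pi_i(v)\pi_j(w).
\]

The linear map $q\mapsto(\dot x_\bG,\dot\alpha_\bG)$ is injective. Indeed, for $q$ in its kernel we have $L_\bG=0$, and \eqref{eq-hess} reads $\xi(\sum q_{ij}\pi_i(v)\pi_j(w))=0$. We can prescribe $\pi(v)\in\CC^k\otimes B_\nu$ and $\pi(w)\in\CC^k\otimes B_0$ arbitrarily. So $\xi(q_{ij}B_\nu B_0)=0$ for all $i,j$, and $q=0$ by \eqref{eq-nonzero}.

On the other hand, $\dot x_\bG\in W_{\nu+1}$ by \eqref{eq-xdot}. When $\dot x_\bG=0$, equation \eqref{eq-adot} confines $\dot\alpha_\bG$ to a space of dimension $h_{-\nu}$. By \eqref{eq-W}, it follows that $\dim E\leq ce+2h+2n(\nu+1)$. Compare the two bounds for $\dim E$ and divide by $\nu+1>4e/\sqrt n$. Since $k\leq c/8$ and $\sqrt n\leq c/60$, we get
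\[
\frac{c^2}{162}\leq\binom k2\leq(k+c+9\sqrt n)\frac{\sqrt n}4+2n\leq\Bigl(\frac{51}{9600}+\frac1{1800}\Bigr)c^2<\frac{c^2}{170}.
\]
This is a contradiction.
\end{proof}

\section{Proof of the main theorem}\label{sec-proof}

As in \cite{HRS}, reducible curves are controlled by an evaluation morphism.

\begin{prop}\label{prop-ev}
Under Hypothesis~\ref{hyp}, evaluation at $s=0$ is a flat morphism $\Mor_e(\PP^1,X)\to X$. Its fibers are terminal lci schemes of pure dimension $ce$.
\end{prop}

\begin{proof}
Near the map given by $x$, the fiber is the zero scheme of
\[
\sigma:V\otimes P_{e-1}\to P_{de-1},\qquad\sigma(v)=\frac{F(x+sv)}s=dF_x(v)+\frac s2\,d^2F_x(v,v)+\cdots .
\]
By Proposition~\ref{prop-rank} and Lemma~\ref{lem-quad}, it is a terminal lci of dimension $(n+1)e-de=ce$. Now $\Mor_e(\PP^1,X)$ is locally cut out by $de+1$ equations in a smooth variety of dimension $(n+1)e+n$, and it has dimension at most $ce+n-1$. So it is an lci of exactly that dimension. A morphism from a Cohen--Macaulay scheme to a smooth variety with fibers of the expected dimension is flat.
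\end{proof}

\begin{thm}\label{thm-main}
Suppose $n+1-d\geq60\sqrt n$. For every $e\geq1$ there is a dense open set $\Omega\subset\PP^N$ over which $C_d$ is flat, such that $C_d|_\Omega$ and all its fibers $\Kbm{X,e}$ are integral, normal lci stacks of the expected dimension with terminal singularities.
\end{thm}

\begin{proof}
Choose $\Omega$ so that every $X\in\Omega$ is smooth, satisfies the conclusion of Proposition~\ref{prop-ev} in degrees $1,\dots,e$, and has $\Kbm{X,e}$ irreducible \cite{RY}. In degree $0$ the evaluation morphism is an isomorphism.

Let $C$ be a connected nodal curve of genus $0$, and distribute the degree $e$ among its components. Order the components so that each one after the first meets the union of the earlier ones in one point. The space of maps $C\to X$ with these degrees is obtained from $X$ by a tower of base changes of evaluation morphisms, one for each component. By Lemma~\ref{lem-flat}, it is a terminal lci of pure dimension $ce+n-1$.

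Let $\mathfrak M$ be the stack of connected nodal curves of genus $0$. It is smooth of dimension $-3$. The morphism $\Kbm{\PP^n,e}\to\mathfrak M$ is smooth and representable, of relative dimension $(n+1)e+n$. The substack $\Kbm{X,e}$ is the zero locus of a section of a bundle of rank $de+1$ \cite[\S10]{S}. Its fibers over $\mathfrak M$ are open in the spaces of maps just described, so they have codimension $de+1$. Hence $\Kbm{X,e}\to\mathfrak M$ is flat. By Lemma~\ref{lem-flat}, applied over a smooth chart of $\mathfrak M$, the stack $\Kbm{X,e}$ is a terminal lci of dimension $ce+n-4$. It is normal and irreducible, hence integral.

Finally, $C_d|_\Omega$ is locally cut out by $de+1$ equations in $\Omega\times\Kbm{\PP^n,e}$, and its fibers have that codimension. So it is flat over $\Omega$ with integral fibers, and thus integral. Lemma~\ref{lem-flat} shows that it is a terminal lci.
\end{proof}

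\section{Multiple covers of unbalanced lines}\label{sec-covers}

Multiple covers of lines form the deepest stratum in Starr's analysis of $C_d$. They also give bad singularities on a general fiber.

\begin{thm}\label{thm-bad}
Suppose $m=n-d\geq2$ and $2m(m-1)\leq n-3$, and let $X$ be general. Then $\Kbm{X,e}$ is not canonical for $e>m(2m-1)$, and it is not log canonical for $e>m(2m-1)+1$.
\end{thm}

\begin{proof}
We use a theorem of H.~Larson \cite[Thm.~1.3]{L}. Let $\mathcal N$ be a bundle on $\PP^1$ of rank $n-2$ and degree $n-d-1$, with summands of degree at most $1$. If $u=h^1(\operatorname{End}\mathcal N)\leq2n-d-3$, then the lines with normal bundle $\mathcal N$ on a general $X$ form a family of dimension $2n-d-3-u$. We take
\[
\mathcal N=\OO(1)^{\oplus(2m-1)}\oplus\OO^{\oplus(n-3m-1)}\oplus\OO(-1)^{\oplus m}.
\]
Our hypothesis gives $n-3m-1\geq(2m-1)(m-2)\geq0$ and $u=m(2m-1)\leq n+m-3=2n-d-3$.

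The scheme $Y=\Mor_e(\PP^1,X)$ is smooth over $\Kbm{X,e}$. By \cite{RY} it is an lci of dimension $(m+1)e+n-1$. We may assume that it is normal. Let $Z\subset Y$ consist of the degree $e$ covers of the lines in one component of the family above. Then $\dim Z=(2e+1)+(n+m-3-u)$, so
\[
\codim_YZ=(m-1)(e-1)+u .
\]
For $f\in Z$ we have $\dim T_fY-\dim Y=h^1(f^*T_X)=m(e-1)$. By Lemma~\ref{lem-nec}, $Y$ can be canonical only if $e-1<u$, and log canonical only if $e-1\leq u$.
\end{proof}

For example, on a general quintic in $\PP^7$ the stack $\Kbm{X,e}$ is not log canonical for $e\geq8$.

\begin{cor}\label{cor-threshold}
For $d\geq5$ we have $d+\sqrt{d/2}<n(d)\leq d+60\sqrt d+3600$.
\end{cor}

\begin{proof}
Theorem~\ref{thm-main} applies when $n\geq(30+\sqrt{d+899})^2$, and this number is at most $d+60\sqrt d+3599$. Theorem~\ref{thm-bad} applies when $m\geq2$ and $d\geq2m^2-3m+3$. This holds for $m=\max(2,\lfloor\sqrt{d/2}\rfloor)$, so $n(d)\geq d+m+1$.
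\end{proof}

\section{A conjecture about $n(d)$}\label{sec-conj}

In Proposition~\ref{prop-h}, the cost $2n\nu$ of twisting has the same order as the quantity being bounded. For this reason our method does not reach the constant in Theorem~\ref{thm-bad}. We expect that multiple covers of lines are asymptotically the worst case, but we have not proved it.

\begin{conj}
As $d\to\infty$, we have $n(d)=d+(1+o(1))\sqrt{d/2}$.
\end{conj}

\begin{thebibliography}{99}
\bibitem{C} H.~Clemens, \emph{Curves on generic hypersurfaces}, Ann. Sci. \'Ecole Norm. Sup. \textbf{19} (1986), 629--636.
\bibitem{E} L.~Ein, \emph{Subvarieties of generic complete intersections}, Invent. Math. \textbf{94} (1988), 163--169.
\bibitem{EM} L.~Ein and M.~Musta\c{t}\u{a}, \emph{Inversion of adjunction for local complete intersection varieties}, Amer. J. Math. \textbf{126} (2004), 1355--1365; arXiv:math/0301164.
\bibitem{F} H.~Flanders, \emph{On spaces of linear transformations with bounded rank}, J. London Math. Soc. \textbf{37} (1962), 10--16.
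\bibitem{G} J.~Glas, \emph{Canonical singularities on moduli spaces of rational curves via the circle method}, arXiv:2405.16648.
\bibitem{GH} J.~Glas and M.~Hase-Liu, \emph{Terminal singularities of the moduli space of curves on low degree hypersurfaces and the circle method}, arXiv:2412.14923.
\bibitem{HRS} J.~Harris, M.~Roth and J.~Starr, \emph{Rational curves on hypersurfaces of low degree}, J. Reine Angew. Math. \textbf{571} (2004), 73--106.
\bibitem{L} H.~Larson, \emph{Normal bundles of lines on hypersurfaces}, Michigan Math. J. \textbf{70} (2021); arXiv:1705.01972.
\bibitem{N} N.~Nakayama, \emph{Zariski-decomposition and abundance}, MSJ Memoirs \textbf{14}, 2004.
\bibitem{Pe} G.~Petridis, \emph{New proofs of Pl\"unnecke-type estimates for product sets in groups}, Combinatorica \textbf{32} (2012), 721--733.
\bibitem{Pu} A.~V.~Pukhlikov, \emph{Birationally rigid Fano--Mori fibre spaces}, arXiv:2305.16219.
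\bibitem{RY} E.~Riedl and D.~Yang, \emph{Kontsevich spaces of rational curves on Fano hypersurfaces}, J. Reine Angew. Math. \textbf{748} (2019), 207--225.
\bibitem{S} J.~Starr, \emph{The Kodaira dimension of spaces of rational curves on low degree hypersurfaces}, arXiv:math/0305432.
\bibitem{V} C.~Voisin, \emph{On a conjecture of Clemens on rational curves on hypersurfaces}, J. Differential Geom. \textbf{44} (1996), 200--213.
\end{thebibliography}

\end{document}
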